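\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\U}{\mathbb U}
\newcommand{\V}{\mathbb V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The polynomial Carleson theorem under the Dini condition}
\author{Claude}
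\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B20, 42B25, 42A20, 46B20}
\keywords{Polynomial Carleson operator, Dini condition, bounded oscillation operators, exponential inequalities, UMD spaces}

\begin{document}

\begin{abstract}
The polynomial Carleson theorem of Lie and Zorin-Kranich states that the maximal modulation of a Calder\'on--Zygmund operator by polynomials of bounded degree is bounded on $L^p$, $1<p<\infty$, provided the kernel is H\"older continuous. Sparse and exponential estimates for such maximal operators need only a Dini continuous kernel, but they take the boundedness as a hypothesis.

We prove that the Dini condition is sufficient for the polynomial Carleson theorem, and that no weaker modulus of continuity is sufficient, even for linear phases. The kernel may be operator-valued, and the only assumption on the Banach spaces is that the domain is superreflexive. In particular, the polynomial Carleson theorem holds in every UMD space. As in Karagulyan's approach to bounded oscillation operators, exponential decay is derived from an oscillation bound, and the combinatorial part is isolated in a proposition that involves neither the function nor the operator.
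\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Maximal polynomial modulations}
This paper determines how much continuity of the kernel the polynomial Carleson theorem requires. Karagulyan's theory of bounded oscillation operators \cite{Kar19,Kar} shows that if a maximally modulated singular integral with a Dini continuous kernel is of weak type, then it satisfies sparse bounds and exponential decay estimates. The weak type inequality is an input of that theory. Here we prove it.

Let $\U$ and $\V$ be complex Banach spaces, with both norms denoted by $\|\cdot\|$. For $x\in\R^n$ we write $|x|=\max_i|x_i|$, and $M$ is the Hardy--Littlewood maximal operator over cubes. A modulus of continuity is a non-decreasing subadditive function $\omega:[0,1]\to[0,\infty)$ with $\omega(0+)=0$.

\begin{definition}
A linear operator $T$, bounded from $L^{p_0}(\R^n,\U)$ to $L^{p_0}(\R^n,\V)$ for some $1<p_0<\infty$, is an $\omega$-Calder\'on--Zygmund operator if there are bounded operators $K(x,y):\U\to\V$, $x\neq y$, such that
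\begin{enumerate}
\item[K1)] $Tf(x)=\int K(x,y)f(y)\,dy$ for compactly supported $f$ and a.e. $x$ outside the support of $f$,
\item[K2)] $\|K(x,y)\|\le C_K|x-y|^{-n}$,
\item[K3)] whenever $|x-x'|\le|x-y|/2$,
\[
\|K(x,y)-K(x',y)\|+\|K(y,x)-K(y,x')\|\le\omega\Big(\frac{|x-x'|}{|x-y|}\Big)\frac1{|x-y|^n}.
\]
\end{enumerate}
\end{definition}

The polynomial Carleson operator associated with $T$ is
\begin{equation}\label{Cd}
\cC_df(x)=\sup_{\deg\phi\le d}\ \sup_{0<a<b}\Big\|\int_{a<|x-y|<b}K(x,y)e^{i\phi(y)}f(y)\,dy\Big\|,
\end{equation}
where $\phi$ runs over real polynomials. Thus $\cC_0$ is the usual maximal truncation. Constants depending only on $n$, $d$, $p_0$, $\|T\|$, $C_K$, $\omega$ and $\U$ are called admissible. The letter $C$ and the sign $\lesssim$ refer to such constants.

\subsection{The Dini condition}
For the Hilbert transform and $d=1$, the $L^p$ bound of \eqref{Cd} is the theorem of Carleson \cite{Car} and Hunt \cite{Hunt}. Sj\"olin \cite{Sjo} extended it to smooth homogeneous kernels on $\R^n$, and Stein and Wainger \cite{SW} treated polynomials in $x-y$ with no linear term. Stein's conjecture for all polynomials of bounded degree was proved by Lie \cite{Lie} for the Hilbert transform and by Zorin-Kranich \cite{Zor} for H\"older continuous kernels on $\R^n$. Becker, van Doorn, Jamneshan, Srivastava and Thiele \cite{BDJST} carried the result to doubling metric measure spaces, again for H\"older kernels. Recently Becker and Durcik \cite{BD} obtained low regularity versions for scalar operators on the line by superposing shifted operators.

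For unmodulated operators the standard assumption is the Dini condition
\begin{equation}\label{dini}
\int_0^1\omega(t)\,\frac{dt}{t}<\infty .
\end{equation}
The weighted and sparse theory of maximal modulations \cite{GMS,DL,Kar19,Kar} assumes an unweighted bound for the maximal operator. In \cite{Kar19,Kar} that theory is developed under \eqref{dini}, while for polynomial phases its hypothesis is supplied by the H\"older results above. To our knowledge it has been open whether \eqref{dini} suffices, even for scalar functions and $n=d=1$.

Recall that a Banach space is superreflexive if and only if it has an equivalent uniformly convex norm.

\begin{theorem}\label{T1}
Let $\U$ be superreflexive, let $\V$ be arbitrary, and let $T$ be an $\omega$-Calder\'on--Zygmund operator with $\omega$ satisfying \eqref{dini}. Then for every $d\ge1$ and $1<p<\infty$,
\[
\|\cC_df\|_{L^p(\R^n)}\le C_p\|f\|_{L^p(\R^n,\U)}.
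\]
\end{theorem}

\begin{theorem}\label{T2}
Let $\omega$ be a modulus of continuity for which \eqref{dini} fails. Then there is a scalar $\omega$-Calder\'on--Zygmund operator $T$ on $\R^n$ such that $T$ and $\cC_0$ are bounded on $L^p$ for all $1<p<\infty$, while $\cC_1$ is not of restricted weak type $(p,p)$ for any $p<\infty$.
\end{theorem}

So the polynomial Carleson theorem holds for all $\omega$-Calder\'on--Zygmund operators if and only if $\omega$ satisfies the Dini condition. Theorem \ref{T1} also removes the a priori hypothesis from the sparse bounds.

\begin{corollary}\label{C1}
Under the assumptions of Theorem \ref{T1}, let $r>1$ and let $f\in L^r(\R^n,\U)$ be supported in a cube $B$. There is a sparse family $\mathcal S$ of cubes such that
\[
\cC_df\le C_r\sum_{G\in\mathcal S}\Big(\frac1{|G|}\int_G\|f\|^r\Big)^{1/r}\one_G\quad\text{a.e. on }B.
\]
Moreover, $\cC_d$ is bounded from $L^p(w,\U)$ to $L^p(w)$ for all $1<p<\infty$ and $w\in A_p$.
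\end{corollary}

\subsection{Functions with values in UMD spaces}
Rubio de Francia \cite{RdF} proved Carleson's theorem in UMD lattices, and Hyt\"onen and Lacey \cite{HL} proved it in complex interpolation spaces between a UMD space and a Hilbert space. Very recently all UMD spaces were reached, by Chang, Jiao, Os\k{e}kowski and Wu \cite{CJOW} for Walsh series and in \cite{UMD} for Fourier series. These results concern linear phases. For polynomial phases we know of no earlier result beyond lattices, not even for the Schatten classes.

\begin{corollary}\label{C2}
Let $\U$ be a UMD space and let $T$ be a scalar Calder\'on--Zygmund operator on $\R^n$ with a H\"older continuous kernel. Then $\cC_d$ is bounded from $L^p(\R^n,\U)$ to $L^p(\R^n)$ for all $d\ge1$ and $1<p<\infty$. For the Hilbert transform this bound characterizes UMD spaces.
\end{corollary}

\begin{remark}
The case of the Hilbert transform with $d=1$ is due to \cite{UMD}, and we claim no novelty for it. Our proof does not use that result, nor the scalar Carleson theorem.
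\end{remark}

\subsection{An exponential inequality}
Theorem \ref{T1} is deduced from the following estimate.

\begin{theorem}\label{T3}
Under the assumptions of Theorem \ref{T1}, let $\|f\|\le\one_F$ with $|F|<\infty$. Then for $0<\lambda\le1$ and $t\ge1$,
\begin{equation}\label{main}
\big|\big\{x:\ \cC_df(x)>C\lambda\big(t+\log^2(2/\lambda)\big),\ M\one_F(x)\le\lambda\big\}\big|\le e^{-t}|F|.
\end{equation}
\end{theorem}

The outer scheme is Carleson's \cite{Car}. One sorts the scales by the size of the local Fourier coefficients, replaces the phase by one from a short list, and pays for the length of the list with an exponential estimate.

One idea is taken from \cite{Kar}, namely that a local weak type bound and an oscillation bound give exponential decay, in any Banach space (Lemma \ref{Lexp}). That paper also separates a function-free proposition from the analysis. Ours is Proposition \ref{Pset}. It bounds a maximally modulated Marcinkiewicz sum of depth $k$ linearly in $k$, and this linear growth is what yields the exact Dini condition.

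The short list of phases is produced by uniform convexity (Proposition \ref{Pcov}). That the geometry of a space limits the number of large Fourier coefficients goes back to Bourgain \cite{Bou82}, and a packing estimate for single tiles with linear phases is also a main result of \cite{UMD}. We measure polynomials by norms attached to cubes as in \cite{Zor}, and we group the scales of regularity into lacunary blocks as in \cite{HRT}.

\section{Preliminary properties of phases and forests}

We use only dyadic cubes of side at most one. For $s\ge0$ let $\cD_s$ be the family of half-open dyadic cubes of side $2^{-s}$, and let $\cD=\bigcup_s\cD_s$. The generation of $Q\in\cD_s$ is $s(Q)=s$, and its neighbours are the $3^n$ cubes of $\cD_s$ that make up $3Q$. We write $Q_s(x)$ for the cube of $\cD_s$ containing $x$, $\av h_Q$ for the mean of $h$ over $Q$, and $E_sh(x)=\av h_{Q_s(x)}$. For a stopping time $\tau$ we put $E_\tau h(x)=E_{\tau(x)}h(x)$, with $E_\infty h=h$.

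Let $\cP$ be the space of real polynomials of degree at most $d$ without constant term, and let $\nu=\dim\cP$. Each $Q\in\cD$ defines a norm on $\cP$,
\[
|\phi|_Q=2^{-s(Q)}\sup_Q\sum_i|\partial_i\phi|.
\]
For some $D=D(n,d)\ge2$ these norms have the following properties.
\begin{enumerate}
\item[P1)] $|\phi(x)-\phi(y)|\le|\phi|_Q$ for $x,y\in Q$, and $|\phi|_{Q'}\le|\phi|_Q/2$ if $Q'$ is a child of $Q$.
\item[P2)] $|\phi|_Q\le D|\phi|_{Q'}$ if $Q'$ is a child or a neighbour of $Q$.
\item[P3)] A $|\cdot|_Q$-ball of radius $B\ge1$ contains at most $(3B)^\nu$ points with mutual distances greater than $1$.
\item[P4)] $|\av{e^{i\phi}}_Q|\le D|\phi|_Q^{-1/d}$.
\end{enumerate}
Here P1) is immediate and P3) is a comparison of volumes. After rescaling to the unit cube, P2) is the equivalence of norms on $\cP$, and P4) is van der Corput's lemma \cite[Proposition 2.1]{SW}.

Until the end of the proof of Theorem \ref{T3} we fix a non-empty finite set $\Phi\subset\cP$. A \emph{pair} is an element of $\cD\times\Phi$. No constant will depend on $\Phi$.

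\begin{definition}
A \emph{forest} $\cF$ is a set of pairs, called tops, together with a number $R\ge2$, called the radius. Its mass is $|\cF|=\sum_{(J,\psi)\in\cF}|J|$. A top $(J,\psi)$ \emph{covers} a pair $(Q,\phi)$ if $Q\subset J$ and $|\phi-\psi|_Q\le R$. The \emph{entry time} $\tau_\cF(x,\phi)$ is the least $s$ such that $(Q_s(x),\phi)$ is covered by some top, and is $\infty$ if there is no such $s$.
\end{definition}

By P1), the pair $(Q_s(x),\phi)$ is covered if and only if $\tau_\cF(x,\phi)\le s$. In particular $\tau_\cF(\cdot,\phi)$ is a stopping time.

To \emph{complete} a forest by a set $\mathcal A$ of pairs, we inspect the pairs of $\mathcal A$ generation by generation, taking pairs with the same cube in a fixed order. We adjoin each pair that is not covered when it is inspected. The resulting forest covers $\mathcal A$, no adjoined pair is covered by the initial forest, and distinct adjoined pairs satisfy
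\begin{equation}\label{greedy}
|\psi-\psi'|_{J'}>R\quad\text{if $(J,\psi)$, $(J',\psi')$ are adjoined and }J'\subset J.
\end{equation}

The \emph{extension} $\bar\cF$ has radius $DR$ and the tops $(J',\psi)$, where $(J,\psi)\in\cF$ and $J'$ is a neighbour of $J$. Then $|\bar\cF|\le3^n|\cF|$, and P2) gives
\begin{equation}\label{ext}
\tau_{\bar\cF}(x,\phi)>s\quad\Rightarrow\quad\tau_\cF(y,\phi)>s\ \text{ for all }y\in3Q_s(x).
\end{equation}

\begin{lemma}\label{Lstab}
Let $\cF$ have radius $R$. If $|\phi-\psi|_{Q_s(x)}\le R/2$ and $\tau_\cF(x,\psi)<s$, then $\tau_\cF(x,\phi)\le s$.
\end{lemma}

\begin{proof}
Some top $(J,\eta)$ covers $(Q_{s-1}(x),\psi)$. By P1) we have $|\psi-\eta|_{Q_s(x)}\le R/2$, so the same top covers $(Q_s(x),\phi)$.
\end{proof}

\begin{lemma}\label{Lseg}
Let $\cG_j$, $j\ge0$, be forests with radii $R_j$ and entry times $\tau_j$, and let $0<\kappa_j\le R_j/2$. Let $\phi\in\Phi$, and suppose that $x\notin3J$ for every top $(J,\psi)$ of $\cG_0$. Then the non-negative integers split into intervals $S_j$, $0\le j\le\infty$, with the following properties.
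\begin{enumerate}
\item[(i)] If $s\in S_j$, then $\tau_i(y,\phi)>s$ for all $y\in3Q_s(x)$ and all finite $i\le j$.
\item[(ii)] For $j<\infty$, removing at most $C+\log_2^+(R_{j+1}/\kappa_j)$ elements from $S_j$ leaves an interval $S_j'$. If $S_j'\ne\varnothing$, there is a top $(J,\psi)$ of $\bar\cG_{j+1}$ such that for all $s\in S_j'$ and $y\in3Q_s(x)$,
\[
Q_s(x)\subset J,\qquad\tau_j(y,\psi)>s,\qquad|\phi-\psi|_{Q_s(y)}\le\kappa_j2^{-(s-\min S_j')}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\sigma_j=\tau_{\bar\cG_j}(x,\phi)$, so that $\sigma_0=\infty$. Define
\[
S_j=\Big\{s:\ \sigma_{j+1}\le s<\min_{i\le j}\sigma_i\Big\},\qquad S_\infty=\Big\{s:\ s<\inf_i\sigma_i\Big\}.
\]
These sets form a partition, and (i) follows from \eqref{ext}.

Suppose $j<\infty$ and $S_j\neq\varnothing$. Let $(J,\psi)\in\bar\cG_{j+1}$ cover $(Q_{\sigma_{j+1}}(x),\phi)$. By P1) and P2),
\[
|\phi-\psi|_{Q_s(y)}\le D^2R_{j+1}2^{-(s-\sigma_{j+1})},\qquad s\in S_j,\ y\in3Q_s(x).
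\]
Remove from $S_j$ its first $\lceil\log_2^+(D^2R_{j+1}/\kappa_j)\rceil$ elements, and also its last element if it has one. This gives the first and third claims of (ii). If $s\in S_j'$, then $\sigma_j>s+1$. Lemma \ref{Lstab}, applied to $\bar\cG_j$ in generation $s+1$, gives $\tau_{\bar\cG_j}(x,\psi)>s$. The second claim now follows from \eqref{ext}.
\end{proof}

\section{Exponential decay for sums of bounded oscillation}

The next lemma is a dyadic form of the exponential estimate for bounded oscillation operators in \cite{Kar}. Its conditions (b) and (c) correspond to the localization and weak type conditions there.

\begin{lemma}\label{Lexp}
Let $v_s$, $s\ge0$, be strongly measurable functions on $\R^n$ with values in a Banach space. Put $Y_{s,s'}=\sum_{s\le\sigma<s'}v_\sigma$ and $Y_s^*=\sup_{s'>s}\|Y_{s,s'}\|$. Suppose that for some $\theta>0$
\begin{enumerate}
\item[(a)] $\|v_s\|\le\theta$,
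\item[(b)] $\|Y_{s,s'}(x)-Y_{s,s'}(x')\|\le\theta$ whenever $Q_{s'}(x)=Q_{s'}(x')$,
\item[(c)] $|\{x\in Q:\ Y_s^*(x)>\theta\}|\le|Q|/e$ for every $Q\in\cD_s$.
\end{enumerate}
Then $|\{Y_0^*>9\theta t\}|\le e^{-t}|\{Y_0^*>\theta\}|$ for $t\ge1$.
\end{lemma}

\begin{proof}
The successors of $Q\in\cD_s$ are defined as the maximal cubes $Q'\subsetneq Q$ such that $\|Y_{s,s(Q')}\|>2\theta$ at some point of $Q'$. By (b) they lie in $\{Y_s^*>\theta\}$. By maximality and (a), we have $\|Y_{s,\sigma}(x)\|\le3\theta$ for all $\sigma$ up to and including the generation of the successor that contains $x$. If $x\in Q$ lies in no successor, this holds for all $\sigma$.

Let $\Omega_l$ be the union of the $l$-fold successors of the cubes of $\cD_0$. Then $Y_0^*\le3\theta l$ outside $\Omega_l$, and (c) gives $|\Omega_l|\le e^{1-l}|\{Y_0^*>\theta\}|$. Take $l=\lceil t\rceil+1\le3t$.
\end{proof}

\begin{lemma}\label{Lcar}
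Let $\alpha_Q\ge0$ satisfy $\sum_{Q\subset Q_0}\alpha_Q\le\beta|Q_0|$ for all $Q_0\in\cD$. Then $Y=\sum_{Q\in\cD}\alpha_Q|Q|^{-1}\one_{3Q}$ satisfies
\[
|\{Y>C\beta t\}|\le e^{-t}\beta^{-1}\sum_Q\alpha_Q,\qquad t\ge1.
\]
\end{lemma}

\begin{proof}
Let $v_s$ be the part of the sum over $\cD_s$. It is constant on the cubes of $\cD_s$ and is at most $3^n\beta$. For $Q_0\in\cD_s$ we have $\int_{Q_0}Y_s^*\le9^n\beta|Q_0|$. So Lemma \ref{Lexp} applies with $\theta=e\,9^n\beta$. Finally, $|\{Y>\theta\}|\le3^n\theta^{-1}\sum_Q\alpha_Q$.
\end{proof}

From now on $T$ is as in Theorem \ref{T1}. Define
\[
T_sh(x)=\int_{3Q_s(x)\setminus3Q_{s+1}(x)}K(x,y)h(y)\,dy,\qquad T_\sharp h=\sup_{0\le s<s'}\Big\|\sum_{s\le\sigma<s'}T_\sigma h\Big\|.
\]
The domain of integration is a union of cubes of $\cD_{s+1}$, and on it $2^{-s-1}\le|x-y|\le2^{1-s}$.

\begin{lemma}\label{LT}
If $\|h\|\le\one_H$, then $|\{T_\sharp h>Ct\}|\le e^{-t}|H|$ for $t\ge1$.
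\end{lemma}

\begin{proof}
We apply Lemma \ref{Lexp} to $v_s=T_sh$. Condition (a) follows from K2). Let $Q_0\in\cD_s$, $Q\in\cD_{s'}$ and $Q\subset Q_0$. For $x\in Q$,
\[
Y_{s,s'}(x)=\int_{3Q_0\setminus3Q}K(x,y)h(y)\,dy.
\]
Using K2) on $5Q$, and K3) with \eqref{dini} outside $5Q$, we obtain (b).

By K1), we have $Y_{s,s'}=T(h\one_{3Q_0})-T(h\one_{3Q})$ a.e. on $Q$. The mean of $\|T(h\one_{3Q})\|$ over $Q$ is at most $3^{n/p_0}\|T\|$. Averaging over $Q$ and using (b), we get
\[
Y_s^*\le C+M\big(\|T(h\one_{3Q_0})\|\big)\quad\text{on }Q_0.
\]
Since $M$ and $T$ are bounded on $L^{p_0}$, a large admissible $\theta$ satisfies
\[
|\{x\in Q_0:\ Y_s^*(x)>\theta\}|\le3^{-n}e^{-1}|H\cap3Q_0|.
\]
This gives (c), and summing over $Q_0\in\cD_0$ gives $|\{Y_0^*>\theta\}|\le|H|$. It remains to note that $T_\sharp h\le2Y_0^*$.
\end{proof}

Put $\omega_1=1$ and $\omega_m=\omega(2^{1-2^{m-1}})$ for $m\ge2$. For $m\ge2$, the $2^{m-2}$ integers $k\in[2^{m-2},2^{m-1})$ satisfy $\omega(2^{-k})\ge\omega_m$. So \eqref{dini} implies
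\begin{equation}\label{cond}
\sum_{m\ge1}2^m\omega_m\le2+4\sum_{k\ge1}\omega(2^{-k})\lesssim1.
\end{equation}

\begin{lemma}\label{Lker}
For every bounded $h$,
\[
\|T_sh(x)\|\lesssim\sum_{m\ge1}\omega_m2^{ns}\int_{3Q_s(x)}\|E_{s+2^m}h\|.
\]
\end{lemma}

\begin{proof}
For $y\in3Q_s(x)\setminus3Q_{s+1}(x)$ let $K_m(y)$ be the value of $K(x,\cdot)$ at the centre of $Q_{s+2^m}(y)$, and put $K_0=0$. Then $K(x,y)=\sum_{m\ge1}(K_m-K_{m-1})(y)$. By K2) and K3) the $m$-th term has norm at most $C\omega_m2^{ns}$. It is constant on the cubes of $\cD_{s+2^m}$, so in its integral against $h$ we may replace $h$ by $E_{s+2^m}h$.
\end{proof}

\section{A function-free proposition}

For a forest $\cF$ with entry time $\tau$, and for $k\ge1$, put
\[
u_{s,k}(x,\phi)=2^{ns}\,|\{y\in3Q_s(x):\ s<\tau(y,\phi)\le s+k\}|,\qquad U_k(x)=\max_{\phi\in\Phi}\sum_{s\ge0}u_{s,k}(x,\phi).
\]
For a single $\phi$, Lemma \ref{Lcar} shows that the sum has size $k$. A union bound over the exponentially many phases that can be distinguished at depth $k$ would lose another factor $k$. We show that there is no such loss.

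\begin{proposition}\label{Pset}
There is $C=C(n,d)$ such that for every forest $\cF$, of any radius,
\[
|\{U_k>Ckt\}|\le e^{-t}|\cF|,\qquad k\ge1,\ t\ge1.
\]
\end{proposition}

\begin{proof}
Let $R$ be the radius of $\cF$, put $R'=2D^{k+1}R$, and set
\[
H(Q,\phi)=\{y\in Q:\ \tau(y,\phi)\le s(Q)+k+1\}.
\]
Let $\cG_0$ be the empty forest of radius $R'$. For $j\ge1$ take the tops of $\cF$ with radius $R'$, and complete this forest by the pairs with $|H(Q,\phi)|>2^{-j}|Q|$. Call the result $\cG_j$. For all $j\ge0$ we then have
\begin{equation}\label{thin}
|H(Q,\phi)|\le2^{-j}|Q|\quad\text{if $(Q,\phi)$ is not covered by }\cG_j.
\end{equation}

\emph{The mass of $\cG_j$.} Say that $(J,\eta)\in\cF$ is attached to an adjoined pair $(Q,\phi)$ if $J\subset Q$ and $|\phi-\eta|_Q\le R'/2$. By \eqref{greedy}, a top is attached to at most one adjoined pair.

Let $(Q,\phi)$ be adjoined and $y\in H(Q,\phi)$. Some $(J,\eta)\in\cF$ covers $(Q_{s(Q)+k+1}(y),\phi)$ with radius $R$, so $|\phi-\eta|_Q\le R'/2$ by P2). We cannot have $Q\subset J$, since then $(Q,\phi)$ would not have been adjoined. Hence $(J,\eta)$ is attached to $(Q,\phi)$. Thus the cubes of the attached tops cover $H(Q,\phi)$, and summing over the adjoined pairs gives
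\begin{equation}\label{massG}
|\cG_j|\le(1+2^j)|\cF|.
\end{equation}

\emph{A single top.} Fix $j\ge0$ and $(J,\psi)\in\bar\cG_{j+1}$. Call a cube $Q$ free if $(Q,\psi)$ is not covered by $\cG_j$. For free cubes $Q\subset3J$ with $s(Q)\ge s(J)$ put
\[
\alpha_Q=|\{y\in Q:\ s(Q)\le\tau(y,\psi)\le s(Q)+k+1\}|,
\]
and put $\alpha_Q=0$ for all other cubes. We claim that
\begin{equation}\label{pack}
\sum_{Q\subset Q_0}\alpha_Q\le(k+2)2^{n-j}|Q_0|,\qquad Q_0\in\cD.
\end{equation}
Each $y$ is counted by at most $k+2$ cubes. So it suffices to show that $|Z|\le2^{n-j}|Q_0|$, where $Z$ is the union of the sets $H(Q,\psi)$ over the free cubes $Q\subset Q_0$. This is trivial for $j=0$.

Let $j\ge1$ and $y\in H(Q,\psi)$ with $Q\subset Q_0$ free. Since $\tau(y,\psi)<\infty$, the point $y$ lies in a maximal non-free cube $S$, and $S\subsetneq Q$. The parent $\hat S$ of $S$ is free and $s(\hat S)\ge s(Q)$, so $y\in H(\hat S,\psi)$. Hence \eqref{thin} gives $|Z\cap S|\le2^{-j}|\hat S|=2^{n-j}|S|$. The cubes $S$ are disjoint, which proves \eqref{pack}.

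Let $Y_{j,J,\psi}=\sum_Q\alpha_Q|Q|^{-1}\one_{3Q}$ and $t_j=t+2j+C_0$. By Lemma \ref{Lcar},
\[
|\{Y_{j,J,\psi}>Ck2^{-j}t_j\}|\le3^ne^{-t_j}|J|.
\]
Let $\Omega$ be the union of these sets over all $j\ge0$ and $(J,\psi)\in\bar\cG_{j+1}$. By \eqref{massG}, we have $|\Omega|\le e^{-t}|\cF|$ if $C_0=C_0(n)$ is large enough.

\emph{Summation.} Fix $x\notin\Omega$ and $\phi\in\Phi$, and apply Lemma \ref{Lseg} to the forests $\cG_j$ with $\kappa_j=R/2$. By (i) and \eqref{thin}, we have $u_{s,k}(x,\phi)\le3^n2^{-j}$ for $s\in S_j$, and $u_{s,k}(x,\phi)=0$ for $s\in S_\infty$. The set $S_j\setminus S_j'$ has at most $Ck$ elements, so it contributes at most $Ck2^{-j}$.

Let $s\in S_j'$, and let $(J,\psi)$ be the top given by (ii). All neighbours of $Q_s(x)$ are free, and $|\phi-\psi|_{Q_s(y)}\le R/2$ for $y\in3Q_s(x)$. Two applications of Lemma \ref{Lstab} to $\cF$ show that for such $y$
\[
s<\tau(y,\phi)\le s+k\quad\Rightarrow\quad s\le\tau(y,\psi)\le s+k+1.
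\]
Hence $\sum_{s\in S_j'}u_{s,k}(x,\phi)\le Y_{j,J,\psi}(x)\le Ck2^{-j}t_j$. Summing over $j$ gives $U_k(x)\le Ckt$.
\end{proof}

\begin{corollary}\label{CV}
The function $V=\sum_{m\ge1}\omega_mU_{2^m}$ satisfies $|\{V>Ct\}|\le e^{-t}|\cF|$ for $t\ge1$.
\end{corollary}

\begin{proof}
Integrating the estimate of Proposition \ref{Pset}, we get $\int(U_k-Ckt)_+\le Cke^{-t}|\cF|$. The number $A=C\sum_m2^m\omega_m$ is admissible by \eqref{cond}, and $\int(V-At)_+\le Ae^{-t}|\cF|$. Chebyshev's inequality gives $|\{V>2At\}|\le e^{-t}|\cF|$.
\end{proof}

\section{Covering the large coefficients}

By a theorem of Pisier \cite{Pis}, a superreflexive space has an equivalent norm such that, for some $2\le q<\infty$ and $c>0$,
\begin{equation}\label{pis}
\Big\|\frac{u+v}2\Big\|^q+c\Big\|\frac{u-v}2\Big\|^q\le\frac{\|u\|^q+\|v\|^q}2 .
\end{equation}
Replacing $\|u\|^q$ by the mean of $\|e^{i\vartheta}u\|^q$ over $\vartheta$, we may take this to be a complex norm. An equivalent norm changes only the constants in our theorems, so we assume that $\U$ satisfies \eqref{pis}. Let $Z$ be a bounded $\U$-valued function on a cube $Q$. Apply \eqref{pis} with $u=Z(x)$ and $v=\av Z_Q$, average over $Q$, and use Jensen's inequality. With $\gamma=2^{1-q}c$ this gives
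\begin{equation}\label{uc}
\gamma\av{\|Z-\av Z_Q\|^q}_Q\le\av{\|Z\|^q}_Q-\|\av Z_Q\|^q.
\end{equation}

In this section $\|f\|\le\one_F$ and $0<\eps\le1$ are fixed. We write
\[
f_\phi=e^{i\phi}f,\qquad[f]_{Q,\phi}=\|\av{f_\phi}_Q\|,\qquad R=(10D/\eps)^d.
\]

\begin{proposition}\label{Pcov}
There is a forest $\cF$ of radius $DR$ with $|\cF|\le\exp(C\log^2(2/\eps))|F|$ such that
\[
\|E_sf_\phi(x)\|\le\eps\quad\text{and}\quad\|E_{s+1}f_\phi(x)\|\le\eps\qquad\text{whenever }s<\tau_\cF(x,\phi).
\]
\end{proposition}

The first lemma says that a large coefficient at $\phi$ forces the martingale of a moderately distant phase $\psi$ to move.

\begin{lemma}\label{Lint}
Let $R\le|\phi-\psi|_Q\le B$, $2^k\ge20B/\eps$ and $\|v\|\le1$. Then
\[
[f]_{Q,\phi}\le\av{\|E_{s(Q)+k}f_\psi-v\|}_Q+\eps/5.
\]
\end{lemma}

\begin{proof}
Put $g=E_{s(Q)+k}f_\psi$ and $\chi=e^{i(\phi-\psi)}$. Then
\[
\av{f_\phi}_Q=\av{(f_\psi-g)\chi}_Q+\av{(g-v)\chi}_Q+v\av\chi_Q.
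\]
On each subcube of generation $s(Q)+k$, the function $f_\psi-g$ has mean zero and norm at most $2$, while $\chi$ oscillates by at most $2^{-k}B$. So the first term has norm at most $\eps/10$. By P4) the same is true of the third.
\end{proof}

Choose $\delta>0$ such that $(1+\delta)^q-1\le\gamma20^{-q}$.

\begin{lemma}\label{Lstep}
Let $\eps\le\mu\le1$, and let $\cF$ be a forest of radius $R$ that covers all pairs with $[f]_{Q,\phi}>(1+\delta)\mu$. Then some forest $\cF'$ of radius $R$ covers all pairs with $[f]_{Q,\phi}>\mu$ and satisfies
\[
|\cF'|\le(2/\eps)^C(|\cF|+|F|).
\]
\end{lemma}

\begin{proof}
Let $k$ be the least integer with $2^k\ge20DR/\eps$, and put $B=D^{k+1}R$. Both $2^k$ and $B$ are at most $(2/\eps)^C$. Replace the cube $J$ of every top of $\cF$ by its ancestor of generation $\max(s(J)-k-1,0)$, and call the new set of tops $\hat\cF$. Then $|\hat\cF|\le(2/\eps)^C|\cF|$.

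Let $\tau$ be the entry time of $\hat\cF$ \emph{taken with radius $B$}. We have
\begin{equation}\label{look}
s<\tau(x,\phi)\quad\Rightarrow\quad\|E_{s+k+1}f_\phi\|\le(1+\delta)\mu\ \text{ on }Q_s(x).
\end{equation}
Indeed, otherwise $\cF$ covers $(Q',\phi)$ for some $Q'\subset Q_s(x)$ of generation $s+k+1$. By P2), the corresponding top of $\hat\cF$ then covers $(Q_s(x),\phi)$ with radius $B$.

Let $\cF'$ be the completion of $\hat\cF$, \emph{taken with radius $R$}, by the pairs with $[f]_{Q,\phi}>\mu$. Let $\cN$ be the set of adjoined pairs. We must estimate its mass.

\emph{Step 1: each new martingale is almost constant.} For $P=(J,\psi)\in\cN$ put $v_P=\av{f_\psi}_J$, and $\tau_P(x)=\max(\tau(x,\psi),s(J))$ for $x\in J$. We construct $G_P\subset J$ with $|G_P|\ge|J|/2$ such that for $x\in G_P$ and finite $s$
\begin{align}
[f]_{Q_s(x),\psi}&>0.9\mu&&\text{if }s(J)\le s\le\tau_P(x),\label{G1}\\
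\av{\|E_{s+k}f_\psi-v_P\|}_{Q_s(x)}&\le0.1\mu&&\text{if }s(J)\le s<\tau_P(x).\label{G2}
\end{align}
If $\tau_P\equiv s(J)$, take $G_P=J$. Otherwise $\tau_P>s(J)$ on all of $J$, and we put $Z=E_{\tau_P+k}f_\psi$. By \eqref{look}, together with the differentiation theorem where $\tau_P=\infty$, we have $\|Z\|\le(1+\delta)\mu$ a.e. on $J$. Also $\av Z_J=v_P$ and $\|v_P\|>\mu$. Hence \eqref{uc} and the choice of $\delta$ give $\av{\|Z-v_P\|}_J\le\mu/20$.

Let $G_P$ be the set of $x\in J$ such that $\av{\|Z-v_P\|}_{Q_s(x)}\le\mu/10$ for all $s\ge s(J)$. The weak type inequality for the dyadic maximal function gives $|G_P|\ge|J|/2$. If $s(J)\le s\le\tau_P(x)$, then $\tau_P\ge s$ on $Q_s(x)$. On this cube we therefore have $E_sf_\psi=E_sZ$ and $E_{s+k}f_\psi=E_{s+k}Z$. This proves \eqref{G1} and \eqref{G2}.

\emph{Step 2: the new phases stay separated.} Let $P=(J,\psi)$ and $P'=(J',\psi')$ be distinct elements of $\cN$, and let $x\in G_P\cap G_{P'}$. We claim that for finite $s$
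\begin{equation}\label{sep}
|\psi-\psi'|_{Q_s(x)}>R\quad\text{if }\max(s(J),s(J'))\le s\le\min(\tau_P(x),\tau_{P'}(x)).
\end{equation}
For the first such $s$ this is \eqref{greedy}. Suppose it holds for $s$ and fails for $s+1$, with both in the stated range. Then $R<|\psi-\psi'|_{Q_s(x)}\le DR$. Lemma \ref{Lint} and \eqref{G2} give $[f]_{Q_s(x),\psi'}\le0.1\mu+\eps/5\le0.3\mu$. This contradicts \eqref{G1} for $P'$.

\emph{Step 3: charging the new tops to the old ones.} Since $|\psi-\psi'|_{Q_s(x)}\to0$, it follows from \eqref{sep} that for each $x$ at most one $P$ satisfies $x\in G_P$ and $\tau_P(x)=\infty$. By \eqref{G1} and the differentiation theorem, almost every such $x$ belongs to $F$.

Now let $x\in G_P$, $P=(J,\psi)$, with $\tau_P(x)=s<\infty$, and put $Q=Q_s(x)$. There is $(I,\eta)\in\hat\cF$ with $Q\subset I$ and $|\psi-\eta|_Q\le B$. We check that either $Q=I$ or $|\psi-\eta|_Q\ge R$. If $Q=J$, this holds because $P$ was adjoined. If $Q\neq J$ and $Q\ne I$, then $s=\tau(x,\psi)$ and the parent of $Q$ lies in $I$. So the distance from $\psi$ to $\eta$ on the parent exceeds $B$, and P2) gives $|\psi-\eta|_Q>B/D\ge R$.

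In view of \eqref{G1}, the cube $Q$ therefore belongs to the family
\[
\cW(I,\eta)=\{I\}\cup\{Q\subset I:\ R\le|\phi-\eta|_Q\le B\text{ and }[f]_{Q,\phi}>0.9\eps\text{ for some }\phi\in\Phi\}.
\]
By \eqref{sep} and P3), for given $x$, $Q$ and $(I,\eta)$ at most $(3B)^\nu$ elements $P$ arise in this way. Consequently
\begin{equation}\label{charge}
\frac12|\cN|\le\sum_{P\in\cN}|G_P|\le|F|+(3B)^\nu\sum_{(I,\eta)\in\hat\cF}\ \sum_{Q\in\cW(I,\eta)}|Q|.
\end{equation}

Let $l$ be the least integer with $2^l\ge20B/\eps$, and let $Q\in\cW(I,\eta)\setminus\{I\}$ have generation $s$. Lemma \ref{Lint} with $v=\av{f_\eta}_Q$ shows that $\av{\|E_{s+l}f_\eta-v\|}_Q\ge\eps/2$. By \eqref{uc},
\[
\gamma(\eps/2)^q|Q|\le\int_Q\big(\|E_{s+l}f_\eta\|^q-\|E_sf_\eta\|^q\big).
\]
The right-hand side is non-negative for every dyadic $Q\subset I$. Its sum over all these cubes telescopes and is at most $l|I|$. So the inner sum in \eqref{charge} is at most $(2/\eps)^C|I|$, and the lemma follows.
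\end{proof}

\begin{proof}[Proof of Proposition \ref{Pcov}]
Let $N$ be the largest integer with $\eps(1+\delta)^N\le1$, so that $N+1\lesssim\log(2/\eps)$. No pair has $[f]_{Q,\phi}>1$. Starting from the empty forest, apply Lemma \ref{Lstep} with $\mu=\eps(1+\delta)^i$ for $i=N,N-1,\dots,0$. We obtain a forest of radius $R$ and mass at most $\exp(C\log^2(2/\eps))|F|$ that covers all pairs with $[f]_{Q,\phi}>\eps$.

Replace every top cube of positive generation by its parent, and replace the radius by $DR$. If $(Q,\phi)$ is not covered by the new forest, then $[f]_{Q',\phi}\le\eps$ for every child $Q'$ of $Q$, and hence $[f]_{Q,\phi}\le\eps$.
\end{proof}

\section{Proofs of Theorems \ref{T3} and \ref{T1}}

\begin{proof}[Proof of Theorem \ref{T3}]
The hypotheses and \eqref{main} are invariant under dilations. The integrals in \eqref{Cd} depend continuously on $\phi$, $a$ and $b$, and their norms do not depend on the constant term of $\phi$. By monotone convergence we may therefore assume that $b\le1$ and that $\phi$ runs over a finite set $\Phi\subset\cP$. The operator is then local, so we may also assume that $F$ is bounded.

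By K2), replacing the set $\{y:|x-y|<b\}$ by $3Q_s(x)$, where $2^{-s-1}<b\le2^{-s}$, changes the integral by at most $CM\one_F(x)$. The same is true for $a$. So it suffices to prove \eqref{main} with $\max_{\phi\in\Phi}T_\sharp f_\phi$ in place of $\cC_df$.

\emph{The forests.} Put $\lambda_j=2^{-j}\lambda$. For $j\ge1$ let $\cF_j$ be the forest of Proposition \ref{Pcov} with $\eps=\lambda_j$. The tops of $\cF_0$ are the pairs $(J,\psi_0)$, where $\psi_0\in\Phi$ is fixed and $J$ runs over the maximal cubes of $\cD$ with $|F\cap J|>3^n\lambda|J|$. Since $F$ is bounded and $\Phi$ is finite, we can give $\cF_0$ a radius so large that each of its tops $(J,\psi_0)$ covers $(J,\phi)$ for all $\phi\in\Phi$. This radius will not enter any estimate.

Write $\tau_j$ for the entry time of $\cF_j$. For every $j\ge0$ we have
\begin{gather}
|\cF_j|\le\exp(C\log^2(2/\lambda_j))|F|,\label{mass}\\
s<\tau_j(y,\phi)\quad\Rightarrow\quad\|E_sf_\phi(y)\|\le6^n\lambda_j,\quad\|E_{s+1}f_\phi(y)\|\le6^n\lambda_j.\label{small}
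\end{gather}

\emph{The exceptional set.} Let $u^j_{s,k}$ and $V_j$ be the functions of Section 4 for the forest $\cF_j$. For $j\ge0$ and $(J,\psi)\in\bar\cF_{j+1}$ put
\[
g_{j,J,\psi}=\one_{3J\cap\{\tau>0\}}E_\tau f_\psi,\qquad\text{where }\tau=\tau_j(\cdot,\psi).
\]
By \eqref{small}, we have $\|g_{j,J,\psi}\|\le6^n\lambda_j\one_{3J}$ a.e. Put $t_j=t+C_1\log^2(2/\lambda_j)$, and let $\Omega$ be the union of all the sets
\[
\{V_j>Ct_j\},\qquad\{T_\sharp g_{j,J,\psi}>C\lambda_jt_j\}.
\]
By Corollary \ref{CV}, Lemma \ref{LT} and \eqref{mass}, a large admissible $C_1$ gives
\[
|\Omega|\le\sum_{j\ge0}e^{-t_j}\big(|\cF_j|+9^n|\cF_{j+1}|\big)\le e^{-t}|F|.
\]

Fix $x\notin\Omega$ with $M\one_F(x)\le\lambda$, and fix $\phi\in\Phi$. Since $\sum_j\lambda_jt_j\lesssim\lambda(t+\log^2(2/\lambda))$, it remains to prove that
\begin{equation}\label{goal}
T_\sharp f_\phi(x)\lesssim\sum_{j\ge0}\lambda_jt_j.
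\end{equation}
Put $W_s=\sum_{i\ge0}\lambda_i\sum_{m\ge1}\omega_mu^i_{s,2^m}(x,\phi)$. Since $x\notin\Omega$,
\begin{equation}\label{W}
\sum_{s\ge0}W_s\le\sum_{i\ge0}\lambda_iV_i(x)\lesssim\sum_{i\ge0}\lambda_it_i.
\end{equation}
As $M\one_F(x)\le\lambda$, the point $x$ lies in no cube $3J$ with $(J,\psi_0)\in\cF_0$. So we may apply Lemma \ref{Lseg} to the forests $\cF_j$ with $\kappa_j=\lambda_j$. The set $S_j\setminus S_j'$ has at most $C\log(2/\lambda_j)\lesssim t_j$ elements.

\emph{Single scales.} Let $s\in S_j$ with $j<\infty$, and let $k\ge1$. Put
\[
H_i=\{y\in3Q_s(x):\ s<\tau_i(y,\phi)\le s+k\},\qquad H=\bigcup_{i\le j}H_i,
\]
so that $2^{ns}|H_i|=u^i_{s,k}(x,\phi)$. By Lemma \ref{Lseg}(i), for $i\le j$ every $y\in3Q_s(x)\setminus H_i$ has $\tau_i(y,\phi)>s+k$. By \eqref{small}, such a point satisfies $\|E_{s+k}f_\phi(y)\|\le6^n\lambda_i$. We use this on $3Q_s(x)\setminus H$ and on each set $H_i\setminus H_{i-1}$.

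The set $H_0$ is a union of top cubes $J$ of $\cF_0$ with $s<s(J)\le s+k$. By maximality, each of them satisfies $\int_J\|E_{s+k}f_\phi\|\le|F\cap J|\le6^n\lambda|J|$. Altogether,
\begin{equation}\label{H}
\|E_{s+k}f_\phi\|\lesssim\lambda_j\ \text{ on }3Q_s(x)\setminus H,\qquad\int_H\|E_{s+k}f_\phi\|\lesssim\sum_{i\le j}\lambda_i|H_i|.
\end{equation}
Lemma \ref{Lker} and \eqref{cond} now give
\begin{equation}\label{single}
\|T_sf_\phi(x)\|\lesssim\lambda_j+W_s,\qquad s\in S_j.
\end{equation}
For $s\in S_\infty$ the same argument works with every $j$, so $\|T_sf_\phi(x)\|\lesssim W_s$.

\emph{The intervals $S_j'$.} Let $(J,\psi)$ be the top given by Lemma \ref{Lseg}(ii), and put $g=g_{j,J,\psi}$. Let $s\in S_j'$. On $3Q_s(x)$ the polynomial $\phi-\psi$ differs from its value at $x$ by at most $2\lambda_j2^{-(s-\min S_j')}$. So K2) gives
\begin{equation}\label{change}
\big\|T_sf_\phi(x)-e^{i(\phi-\psi)(x)}T_sf_\psi(x)\big\|\lesssim\lambda_j2^{-(s-\min S_j')}.
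\end{equation}

Next we compare $f_\psi$ with $g$. We have $3Q_s(x)\subset3J$ and $\tau_j(\cdot,\psi)>s$ on $3Q_s(x)$, so on this set $g=E_{\tau_j(\cdot,\psi)}f_\psi$. Hence for $y\in3Q_s(x)$ the mean $E_{s+k}(f_\psi-g)(y)$ vanishes unless $\tau_j(y,\psi)<s+k$. In the latter case $\tau_j(y,\phi)\le s+k$ by Lemma \ref{Lstab}, so $y\in H_j$. For such $y$, property P1) and the bound for $g$ give
\[
\|E_{s+k}(f_\psi-g)(y)\|\le\|E_{s+k}f_\phi(y)\|+\lambda_j+6^n\lambda_j.
\]
By \eqref{H},
\[
\int_{3Q_s(x)}\|E_{s+k}(f_\psi-g)\|\lesssim\sum_{i\le j}\lambda_i|H_i|,
\]
and Lemma \ref{Lker} yields
\begin{equation}\label{err}
\|T_s(f_\psi-g)(x)\|\lesssim W_s.
\end{equation}
From \eqref{change}, \eqref{err} and $x\notin\Omega$, we obtain for every finite interval $S\subset S_j'$
\begin{equation}\label{tree}
\Big\|\sum_{s\in S}T_sf_\phi(x)\Big\|\lesssim T_\sharp g(x)+\lambda_j+\sum_{s\in S}W_s\lesssim\lambda_jt_j+\sum_{s\in S}W_s.
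\end{equation}

An arbitrary finite interval of scales meets each $S_j'$ in an interval. We use \eqref{tree} for these intersections, and \eqref{single} with the remark after it for all other scales. Together with \eqref{W} this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\|f\|\le\one_F$ and $1<p<\infty$. With $\lambda=1$, inequality \eqref{main} gives $|\{\cC_df>Ct\}|\le e^{-t}|F|$ for $t\ge1$. Next take $t=1$. Since $|\{M\one_F>\lambda\}|\lesssim|F|/\lambda$ and $\lambda(1+\log^2(2/\lambda))\le C_p\lambda^{1/p}$, we get
\[
|\{\cC_df>C_p\lambda^{1/p}\}|\lesssim|F|/\lambda,\qquad0<\lambda\le1.
\]
Together these estimates give $|\{\cC_df>\mu\}|\le C_p\mu^{-p}|F|$ for all $\mu>0$.

Now let $f\in L^p(\R^n,\U)$, and write $f=\|f\|u$ with $\|u\|\le1$. The sublinear operator $h\mapsto\cC_d(hu)$, acting on scalar functions, is of restricted weak type for every exponent in $(1,\infty)$, with constants independent of $u$. By the Marcinkiewicz interpolation theorem in its restricted form \cite[Theorem V.3.15]{SWe} it is bounded on $L^p$. Take $h=\|f\|$.
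\end{proof}

\section{Sharpness and corollaries}

\subsection{Necessity of the Dini condition}
\begin{proof}[Proof of Theorem \ref{T2}]
The failure of \eqref{dini} means that $\sum_k\omega(4^{-k})=\infty$. Fix a smooth $\rho\ge0$ supported in $\{1<|x|<2\}$ with $\int\rho=1$. Put
\[
K_k(x,y)=2^{-kn}\rho\big(2^{-k}(x-y)\big)e^{i(y_1-x_1)\sin x_1},\qquad K=c\sum_{k\ge1}\omega(4^{-k})K_k.
\]
We have $|K_k|\lesssim2^{-kn}$ and $|\nabla K_k|\lesssim2^{-kn}2^k$, and K2) is clear. Suppose one variable is moved by $t|x-y|$ with $t\le1/2$. Only the boundedly many terms with $2^k\sim|x-y|$ change, and each such $K_k$ changes by at most $C2^{-kn}\min(1,4^kt)$. Subadditivity gives $\omega(4^{-k})\min(1,4^kt)\le2\omega(t)$. So K3) holds if $c>0$ is small.

Let $A_k$ be the operator with kernel $K_k$. The kernel of $A_kA_k^*$ vanishes for $|x-x'|>2^{k+2}$. By integration by parts in $y_1$, it is at most
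\[
C2^{-kn}\big(1+2^k|\sin x_1-\sin x_1'|\big)^{-1}.
\]
The set of $x'$ with $|\sin x_1-\sin x_1'|<2^{-k/2}$ occupies at most the proportion $C2^{-k/4}$ of any cube of side at least one. Schur's test gives $\|A_k\|_{L^2\to L^2}\lesssim2^{-k/8}$. The operators $A_k$ are uniformly bounded on $L^1$ and $L^\infty$, so their norms on $L^p$ decay geometrically for $1<p<\infty$. Thus $T=c\sum_k\omega(4^{-k})A_k$ is bounded on $L^p$. So is $\cC_0$, because $\cC_0f\lesssim\sum_k|A_kf|+Mf$.

Finally, let $f$ be the indicator function of $\{|y|\le2^{N+2}\}$, and let $|x|\le2^N$. Take $\phi(y)=-y_1\sin x_1$, $a=1$ and $b=2^{N+1}$ in \eqref{Cd}. The oscillation cancels, and $\cC_1f(x)\ge c\sum_{k\le N}\omega(4^{-k})$. This bound tends to infinity with $N$ and holds on a set of measure $4^{-n}\|f\|_1$.
\end{proof}

\subsection{Sparse and weighted bounds}
We use the following case of \cite[Theorem 1.1]{Kar}, for the doubling basis of cubes. Suppose a sublinear operator $S$ on $L^r(\R^n,\U)$ is of weak type $(r,r)$ and satisfies, for every cube $B$ and every $f$ vanishing on $3B$,
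\begin{equation}\label{loc}
|Sf(x)-Sf(x')|\lesssim\sup_{A\supset B}\av{\|f\|^r}_A^{1/r},\qquad x,x'\in B,
\end{equation}
where $A$ runs over cubes. Then $S$ satisfies the sparse bound stated in Corollary \ref{C1}.

\begin{proof}[Proof of Corollary \ref{C1}]
The weak type bound for $\cC_d$ is given by Theorem \ref{T1}. To check \eqref{loc}, fix $\phi$, $a$, $b$ in \eqref{Cd}, and let $\ell$ be the side of $B$. By K2), K3) and \eqref{dini}, replacing $K(x,y)$ by $K(x',y)$ costs at most $C\sup_{A\supset B}\av{\|f\|}_A$. Moving the centre of the truncation from $x$ to $x'$ affects only points $y\notin3B$ with $|x-y|$ within $\ell$ of $a$ or of $b$. By K2) this has the same cost. So the sparse bound holds.

The sparse operator is bounded on $L^p(w)$ if $p>r$ and $w\in A_{p/r}$; see for example \cite{DL}. Every $w\in A_p$ belongs to $A_{p/r}$ for some $1<r<p$. Letting $B$ increase to $\R^n$ gives the weighted estimate.
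\end{proof}

\subsection{Banach-valued examples}
\begin{proof}[Proof of Corollary \ref{C2}]
UMD spaces are superreflexive \cite[Chapter 4]{HNVW}. By Figiel's theorem \cite{Fig}, a scalar Calder\'on--Zygmund operator with a H\"older continuous kernel extends boundedly to $L^2(\R^n,\U)$ when $\U$ is UMD. So Theorem \ref{T1} applies with $\V=\U$. Conversely, if $\cC_d$ is bounded for the Hilbert kernel, then the Hilbert transform is bounded on $L^p(\R,\U)$. By Bourgain's theorem \cite{Bou83}, the space $\U$ is UMD.
\end{proof}

\noindent\textbf{Remarks:}
\begin{enumerate}
\item Theorem \ref{T1} is not confined to UMD spaces. If $\U$ satisfies \eqref{pis}, the Littlewood--Paley function of order $q$ for the Poisson semigroup is bounded on $L^p(\R^n,\U)$ by \cite{MTX}. It is the norm of a Calder\'on--Zygmund operator with values in $\V=L^q(dt/t,\U)$, to which the theorem applies.
\item The kernel in Theorem \ref{T2} is not of convolution type. We do not claim that \eqref{dini} is optimal among convolution kernels.
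\item We do not know whether superreflexivity can be weakened in Theorem \ref{T1}. It is used only in Proposition \ref{Pcov}, which is also the only source of the square on the logarithm in \eqref{main}.
\end{enumerate}

\end{document}
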